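\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\bS}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\mush}{\mu\mathsf{Sh}}
\newcommand{\muhom}{\mu\mathit{hom}}
\newcommand{\sHom}{\mathcal H\mathit{om}}
\newcommand{\Hom}{\mathsf{Hom}}
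\newcommand{\End}{\mathsf{End}}
\newcommand{\Mod}{\mathsf{Mod}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Bet}{\mathsf{Bet}}
\newcommand{\dR}{\mathsf{dR}}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Fukaya categories of symplectic resolutions and categories $\mathcal O$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conical symplectic resolution with a Hamiltonian $\CC^\times$-action having finitely many fixed points contains a distinguished Lagrangian, the category $\cO$ skeleton. For hypertoric varieties and complex coefficients, C\^ot\'e--Gammage--Hilburn showed that microsheaves on this skeleton form the derived category of category $\cO$.

We prove that for every such resolution, every commutative coefficient ring and every $B$-field, microsheaves on the skeleton are the modules over a quasi-hereditary algebra concentrated in degree zero, compatibly with the perverse t-structure. It follows that the known embedding of regular holonomic DQ-modules on the skeleton into the partially wrapped Fukaya category extends to a derived equivalence. The proof obtains the standard objects as limits of holomorphic thimbles in a twistor deformation, and computes their morphisms by a microlocal form of hyperbolic localization.
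\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Category $\cO$}
The principal block of the BGG category $\cO$ can be realized as Schubert-constructible perverse sheaves on a flag variety. In this realization, two basic facts follow from the geometry of the Schubert cells: the category is highest weight, and its derived category is the entire constructible derived category \cite[\S3]{BGS}. This paper establishes the analogous facts for microsheaves on symplectic resolutions.

Let $X$ be a \emph{conical symplectic resolution} \cite[\S2]{BPW}. Thus $X$ is a smooth variety of dimension $2n$ with an algebraic symplectic form $\Omega$, the map $X\to\operatorname{Spec}\CC[X]$ is a projective resolution, and a torus $\bS=\CC^\times$ acts on $X$, scaling $\Omega$ with positive weight and contracting $\operatorname{Spec}\CC[X]$ to a point. As in \cite{BLPW}, we fix a Hamiltonian action of $\TT=\CC^\times$ which commutes with $\bS$ and has finitely many fixed points. The \emph{category $\cO$ skeleton} is
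\[
\LL:=\{x\in X\mid \lim_{z\to0}z\cdot x\text{ exists, where }z\in\TT\}.
\]
The de Rham category $\cO$ consists of DQ-modules supported on $\LL$. We use the version which appears in the microlocal Riemann--Hilbert correspondence.

\begin{definition}\label{def:dR}
Let $\cO^{\dR}$ be the abelian category of regular holonomic $\bS$-equivariant modules, supported on $\LL$, over the canonical quantization of $X$. In the notation of \cite{CKNS2}, this is $(\cW_X,F_X)\text{-mod}_{rh,\LL}$.
\end{definition}

On the Betti side, fix a commutative ring $R$. The real symplectic manifold $(X,\Re\Omega)$ has a canonical Maslov datum \cite{CKNS1}, which we twist by an arbitrary class $\beta\in H^2(X;R^\times)$, the $B$-field. Since $X$ is simply connected, this accounts for all Maslov data, including those defined by polarizations. We obtain a stable category $\mush_\LL(\LL)$ of microsheaves \cite{Sh,NS}. An object is \emph{perverse} if its microstalks at the smooth points of $\LL$ lie in degree zero.

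\begin{definition}
The \emph{Betti category $\cO$} is the category $\cO^{\Bet}_{R,\beta}$ of perverse microsheaves on $\LL$ whose microstalks are finitely generated $R$-modules.
\end{definition}

\subsection{Conical symplectic resolutions}
The main theorem of C\^ot\'e--Gammage--Hilburn \cite{CGH} says that when $X$ is hypertoric and $R=\CC$, there is a t-exact equivalence between $\mush_\LL(\LL)$, taken with the cotangent polarization, and the modules over a finite-dimensional algebra governing category $\cO$. Their proof is an explicit computation, which uses the Koszulity of the de Rham algebra. Before that, the Fukaya category had been identified with a derived category $\cO$ for cotangent bundles of partial flag varieties (by \cite{BGS} and the comparison with constructible sheaves, see \cite{GPS}) and for two-block nilpotent slices in type $A$ \cite{MS}.

For general $X$, C\^ot\'e--Kuo--Nadler--Shende \cite{CKNS2} obtained an equivalence of abelian categories $\cO^{\dR}\simeq\cO^{\Bet}_{\CC,1}$. As they point out, it lifts to derived categories only if the microsheaf category is the derived category of its heart. This is not a formal matter: it fails for the zero section of $T^*\mathbb P^1$. Our main result is that it holds for every category $\cO$ skeleton.

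\begin{theorem}\label{thm:main}
For every $X$, $\TT$, $R$ and $\beta$ as above, there is an equivalence of stable categories
\[
\mush_\LL(\LL)\simeq\Mod_A,
\]
where $A=A_{R,\beta}$ is an $R$-algebra concentrated in degree zero, finitely generated and projective as an $R$-module. Moreover:
\begin{enumerate}
\item The degrees of microstalks define a t-structure on the left-hand side, and it corresponds to the standard t-structure on the right-hand side.
\item The algebra $A$ is split quasi-hereditary, with standard modules indexed by $X^\TT$.
\item The formation of $A$ commutes with change of coefficient ring. In particular, every $A_{R,\beta}$ is a specialization of one algebra over the group ring $\ZZ[H_2(X;\ZZ)]$.
\end{enumerate}
\end{theorem}

Here $\Mod_A$ is the unbounded derived category of right modules; the meaning of (2) over a ring is recalled in \S\ref{ssec:proof}. Passing to compact objects gives the following.

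\begin{corollary}\label{cor:field}
If $R$ is a field, then $\cO^{\Bet}_{R,\beta}$ is a highest weight category and $\mush_\LL(\LL)^c\simeq D^b(\cO^{\Bet}_{R,\beta})$. If $R=\CC$ and $\beta=1$, then $\mush_\LL(\LL)^c\simeq D^b(\cO^{\dR})$.
\end{corollary}

\begin{remark}
For hypertoric $X$ and the Maslov datum of \cite{CGH}, the complex algebra $A$ is the one computed there. For general $X$ we do not give a presentation of $A$, and we prove nothing about Koszulity. Our de Rham statement is confined to the category of Definition \ref{def:dR}, because it relies on \cite{CKNS2}. We expect that the category of \cite{BLPW} for a quantization of arbitrary period is $\cO^{\Bet}_{\CC,\beta}$, with $\beta$ the exponential of the period, but we do not prove this.
\end{remark}

\subsection{Fukaya categories}
Let $\cW(X,\partial_\infty\LL)$ be the idempotent-complete pretriangulated Fukaya category of $(X,\Re\Omega)$, stopped at the boundary of $\LL$. The comparison with microsheaves in \cite{GPS} requires a stable polarization, which exists for instance on quiver varieties and hypertoric varieties.

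\begin{corollary}\label{cor:fuk}
Suppose $X$ is stably polarized, and let $\beta$ be the corresponding $B$-field. Over any commutative ring $R$,
\[
\cW(X,\partial_\infty\LL)^{op}\simeq\Perf_{A_{R,\beta}}.
\]
This category has a full exceptional collection indexed by $X^\TT$, and the wrapped Floer cohomology between cocores of $\LL$ is finitely generated, projective and concentrated in degree zero.
\end{corollary}

\subsection{Outline of the proof}
The skeleton is a union of affine cells, one for each fixed point. On a flag variety one would extend the constant sheaf on a cell by zero, and deduce from Artin vanishing that the result is perverse. Microsheaves have no such extension functor a priori, and we need substitutes for both steps.

In \S\ref{sec:geometry} we deform $X$ along a twistor line, in a direction which preserves $\Re\Omega$. Each cell becomes a closed holomorphic Lagrangian, which we call a thimble. In \S\ref{sec:standard} we quantize the thimbles and take nearby cycles as the deformation parameter tends to zero, from the right or from the left. This produces objects $\Delta_i$ and $\nabla_i$. Their microstalks are computed by intersecting holomorphic Lagrangians, so they lie in a single degree and have no torsion.

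In \S\ref{sec:microlocal} we show that a fixed point contributes nothing to $\Hom(F,G)$ as soon as a certain Morse group of $F$, or the opposite Morse group of $G$, vanishes there. These groups vanish for $\Delta_i$ and $\nabla_i$, because the deformation separates the values of the moment map at the fixed points. The theorem then follows formally in \S\ref{sec:betti}.

Several ideas are borrowed. Degenerating attracting sets in a deformation of $X$ is the idea behind stable envelopes \cite{MO}, and twistor families are used to study standard objects in \cite{BLPW}. That standard objects should be thimbles is the heuristic recorded in \cite{CGH}, and is proved for nilpotent slices in \cite{MS}. Our limits are instances of the gapped specialization of Nadler--Shende \cite{NS}, and our use of a principal bundle is a variant of their descent argument. Proposition \ref{prop:local} is a microlocal relative of Braden's hyperbolic localization \cite{Br}. The final algebra is modeled on \cite[\S3]{BGS}.

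\section{Geometry of symplectic resolutions}\label{sec:geometry}

\subsection{Distinguished Lagrangians}\label{ssec:lagrangians}
Contracting $\Omega$ with the generator of $\bS$ and dividing by the weight gives a primitive of $\Omega$. Let $\lambda$ be its real part, and let $\omega=d\lambda=\Re\Omega$. Hamiltonian vector fields are defined by $\iota_{Y_f}\omega=-df$. We write $V=X\times\RR$ for the contactization, with contact form $dt+\lambda$, and identify $\LL$ with $\LL\times\{0\}$.

Let $v$ be the vector field generating $\RR_{>0}\subset\TT$. It preserves $\lambda$, so its Hamiltonian is $h:=\lambda(v)$. The set of points flowing to a given fixed point as $z\to0$ is an affine space. It is Lagrangian and invariant under both tori. Hence $\lambda$ restricts to zero on it, and $h$ vanishes on $\LL$.

Choose an $\bS\times\TT$-equivariant closed embedding $X\subset\mathbb P^a\times\CC^b$, with positive $\bS$-weights on $\CC^b$. Let $\kappa$ be the induced K\"ahler form, and let $\Phi$ be the moment map for the circle in $\TT$, so that $v=\nabla\Phi$. It is a Morse function. The set $\LL$ is cut out by the coordinates of negative $\TT$-weight on $\CC^b$, and the coordinates of weight zero take finitely many values on it. Therefore $\LL$ is closed, and $\Phi|_\LL$ is proper and bounded below.

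Number the fixed points $p_1,\dots,p_N$ so that $\Phi(p_1)\ge\dots\ge\Phi(p_N)$, and let $\LL_i$ be the cell of $p_i$. A limit of gradient trajectories is a broken trajectory, so the set
\begin{equation}\label{eq:closure}
\LL_i\cup\bigcup_{\Phi(p_j)>\Phi(p_i)}\LL_j
\end{equation}
is closed. In particular $\LL_{\le i}:=\bigcup_{j\le i}\LL_j$ is closed, and $\LL_i$ is open in it.

For $e\gg0$, the moment map of the cocharacter $z\mapsto(z^e,z)$ of $\bS\times\TT$ is an exhausting Morse function with even indices, and its gradient is a multiple of a Liouville field. So $X$ is Weinstein up to deformation of $\lambda$, is simply connected, and has free homology. We fix a number $c>\Phi(p_1)$ and a relatively compact open set $X'\subset X$, homotopy equivalent to $X$, which contains $\LL\cap\{\Phi\le c+1\}$.

\subsection{The twistor family}
We use the universal Poisson deformation of Namikawa and Kaledin. It is a smooth family of symplectic varieties over $H^2(X;\CC)$ with central fiber $X$, in which the symplectic form on the fiber over $\zeta$ has class $\zeta$ \cite[\S2.1]{BPW}. The action of $\TT$ extends to a fiberwise symplectic action; see \cite[\S4]{Kam}.

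\begin{lemma}\label{lem:twistor}
For real $s$ near $0$, a neighborhood of $\overline{X'}$ carries complex structures $I_s$, holomorphic symplectic forms $\Omega_s$ with real part $\omega$, and functions $h_s$. They depend smoothly on $s$, are the given structures at $s=0$, and have the following properties.
\begin{enumerate}
\item The Hamiltonian field $v_s$ of $h_s$ has $I_s$-holomorphic flow, and its zeros are the points $p_j$.
\item $h_s(p_j)-h_s(p_i)=-s\,(\Phi(p_j)-\Phi(p_i))$ for all $i,j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restrict the deformation to the classes $\zeta=-\sqrt{-1}\,s[\kappa]$, and trivialize it smoothly near a large compact subset of $X$. The forms $\Re\Omega_s$ are exact, so by Moser's argument we may assume they equal $\omega$. The zeros of $v$ are nondegenerate, so they deform smoothly, and a Hamiltonian diffeomorphism keeps them at the points $p_j$. Let $v_s$ generate $\RR_{>0}\subset\TT$ on the fiber over $\zeta$. It is Hamiltonian because $H^1(X;\RR)=0$. This gives (1).

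For (2), sweep a path from $p_i$ to $p_j$ by the circle in $\TT$. The homology class of the resulting sphere does not depend on $s$. We have
\[
\iota_{I_sv_s}\Im\Omega_s=-dh_s,\qquad \iota_{I_0v}\kappa=-d\Phi.
\]
So the integrals of $\Im\Omega_s$ and of $\kappa$ over the sphere are the same multiple of $h_s(p_j)-h_s(p_i)$ and of $\Phi(p_j)-\Phi(p_i)$. Now use $[\Im\Omega_s]=-s[\kappa]$.
\end{proof}

Let $\rho$ denote distance to the fixed set, and let $C$ denote positive constants independent of $s$. Since $v_s-v=O(|s|\rho)$ and $d\Phi=O(\rho)$, for small $s$ we have
\begin{equation}\label{eq:lyapunov}
v_s\Phi\ge C^{-1}\rho^2\qquad\text{on }\overline{X'}.
\end{equation}

\subsection{Thimbles}\label{ssec:thimbles}
Fix $i$. For small $s\ne0$, define the \emph{thimble} $T_s$ to be the part of the unstable manifold of $p_i$ for $v_s$ on which $\Phi\le c+1$.

\begin{lemma}\label{lem:thimble}
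\begin{enumerate}
\item $T_s$ is a compact, embedded, $I_s$-holomorphic Lagrangian disk in $X'$, on which $h_s=h_s(p_i)$. It depends smoothly on $s\neq0$, and near $p_i$ it converges smoothly to $\LL_i$ as $s\to0$.
\item All limit points of $T_s$ as $s\to0$ lie in the set \eqref{eq:closure}.
\item The primitive $g_s$ of $\lambda|_{T_s}$ with $g_s(p_i)=0$ tends to zero uniformly as $s\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:lyapunov}, segments of $v_s$-trajectories issuing from $p_i$ subconverge, as $s\to0$, to broken $v$-trajectories issuing from $p_i$. These lie in \eqref{eq:closure}. Thus for small $s$ no such trajectory leaves $X'$ before reaching $\Phi=c+1$, and (2) holds.

No trajectory from $p_i$ converges to another zero $p_j$. Indeed, this would force $\Phi(p_j)>\Phi(p_i)$ and $h_s(p_j)=h_s(p_i)$, contradicting Lemma \ref{lem:twistor}(2). So every nonconstant trajectory crosses $\Phi=c+1$, and does so transversally. Part (1) follows from the unstable manifold theorem with parameters.

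Part (3) is clear on a small fixed neighborhood of $p_i$, since $\lambda|_{\LL_i}=0$. Everywhere on $T_s$ we have
\[
v_sg_s=\lambda(v_s)=h_s-h_s(p_i)+O(s)=O(s).
\]
It therefore suffices to show that trajectories spend time $O(\log(1/|s|))$ outside that neighborhood. Near a fixed point $p_j$ with $\Phi(p_j)>\Phi(p_i)$, both $h_s-h_s(p_j)$ and $\Phi-\Phi(p_j)$ are $O(\rho^2)$. On $T_s$, the first has absolute value at least $C^{-1}|s|$. So \eqref{eq:lyapunov} gives
\[
v_s\Phi\ge C^{-1}\bigl(|s|+|\Phi-\Phi(p_j)|\bigr)
\]
there. Away from these fixed points, $v_s\Phi$ is bounded below. Integrating gives the bound on the time.
\end{proof}

Let $T_s^\uparrow=\{(x,-g_s(x))\}\subset V$ be the Legendrian lift. We close it up without creating short Reeb chords.

\begin{lemma}\label{lem:sphere}
For some small $b_0>0$ and all small $s\ne0$, there is a smooth family of embedded Legendrian spheres $S_s\subset X'\times(-\frac12,\frac12)$, all of whose Reeb chords have length $2b_0$. Over $\{\Phi<c\}$, the sphere $S_s$ consists of $T_s^\uparrow$ and its translate by $2b_0$.
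\end{lemma}

\begin{proof}
On a fixed neighborhood of $\LL\cap\{\Phi=c\}$, let $r$ be the function with $r=0$ on $\{\Phi=c\}$ and $v_sr=1$. It is smooth in $s$, including at $s=0$. Fix a small $\delta>0$. Choose a function $b(r)$ for $r\le2\delta$ with small derivative, which equals a constant $b_0$ for $r\le\delta$, has $b'<0$ on $(\delta,2\delta)$, and is a positive multiple of $(2\delta-r)^{3/2}$ near $2\delta$. Regard $b(r)$ as a contact Hamiltonian, equal to $b_0$ on $\{\Phi\le c\}$. Its flows $\theta^\pm$ for time $\pm1$ preserve $r$ and change $h_s$ by $\mp b'(r)$. Where $r\le\delta$, they translate $t$ by $\pm b_0$.

Truncate $T_s^\uparrow$ at $r=2\delta$, and let $S_s$ be the union of its images under $\theta^+$ and $\theta^-$, translated by $b_0$. The two halves fit together smoothly in the coordinate $\pm\sqrt{2\delta-r}$. Two points of $S_s$ over the same point of $X$ have the same values of $r$ and of $h_s$. If they are distinct, they lie in different halves, with $b'(r)=0$ and $r\neq2\delta$. Then $r\le\delta$, and they differ by $2b_0$.
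\end{proof}

\section{Microlocal preliminaries}\label{sec:microlocal}

\subsection{Categories of microsheaves}\label{ssec:facts}
As is customary \cite{NS,GPS}, we use the results of \cite{KS} for unbounded complexes. We also need the following standard facts.

\begin{enumerate}
\item[(M1)] A contact manifold with Maslov datum carries a sheaf of categories $\mush$. In each contact chart it is the sheaf of microsheaves on a cosphere bundle, and its Hom sheaves are given by $\muhom$ \cite{Sh,NS}. A compactly supported contact isotopy of $S^*E$ acts on sheaves on $E$, and moves microsupports by the isotopy \cite{GKS}.

\item[(M2)] Microsheaves on a smooth Legendrian $K$ are twisted local systems. The twist is trivial if $K$ is $2$-connected, and then $K$ carries a rank one object $R_K$ \cite{Gu,NS}.

\item[(M3)] The sheaf $\mush$ is invariant under stabilization, also in families \cite{Sh,NS}. Thus it is unchanged if we multiply the ambient manifold by $T^*\RR^m$ and supports by $\RR^m$. Likewise, let $\pi:\wt X\to X$ be a principal bundle for a compact group $Q$, with connection $\vartheta$. Let $\wt V$ be a neighborhood of $\{\xi=0\}$ in $\wt X\times\mathfrak q^*\times\RR$, with contact form $dt+\pi^*\lambda+\langle\xi,\vartheta\rangle$. Locally over $X$, it is a neighborhood of $V\times Q$ in $V\times T^*Q$. For the induced Maslov datum, the microsheaves on $\wt V$ supported in $\{\xi=0\}$ form the sheaf $\pi^*\mush_V$.

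\item[(M4)] The category $\mush_\LL(\LL)$ is presentable, and its microstalk functors preserve limits and colimits \cite{GPS}.

\item[(M5)] (Doubling.) Let $S\subset S^*E$ be a closed smooth Legendrian, and let $S^u$ be a small positive Reeb pushoff. Every microsheaf on $S$ is the microlocalization along $S$ of a sheaf on $E$ with microsupport at infinity in $S\sqcup S^u$ \cite{Gu,NS,KL}.
\end{enumerate}

Write $\cC=\mush_\LL(\LL)$, and let $\cC_i\subset\cC$ be the subcategory of objects supported on $\LL_{\le i}$. For each $j$, choose a smooth point $x_j$ of $\LL$ in $\LL_j\cap\{\Phi<c\}$, and let $\mu_j:\cC\to\Mod_R$ be the microstalk there. Every microstalk functor is isomorphic to some $\mu_j$, since the smooth points of $\LL$ in each component form a connected set. As $\LL_i$ is contractible and open in $\LL_{\le i}$, the functor $\mu_i$ on $\cC_i$ is simply restriction to $\LL_i$. Its kernel is $\cC_{i-1}$, where $\cC_0=0$.

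The flow of $v$ is a contact isotopy preserving $\LL$, so $\mush_\LL$ is locally constant along its orbits. Hence restriction to $\LL\cap\{\Phi<c\}$ is an equivalence on $\cC$ and on each $\cC_i$.

\subsection{Morse groups and nearby cycles}
Let $K$ be a smooth Legendrian disk through a point $z$ of a manifold with a contact form. The \emph{Morse group} of a microsheaf $F$ is
\[
m_K(F):=\muhom(R_K,F)_z.
\]
It is defined up to shift. In a chart where $K$ is the conormal to $\{u=\varphi(y)\}$, it is the stalk of $\Gamma_{\{u\ge\varphi\}}(F)$. Write $K^a$ for the image of $K$ under the Reeb flow for time $a$.

\begin{definition}
The disk $K$ is a \emph{test} for a closed set $\Lambda$ at $z$ if, near $z$, the union of the $K^a$ meets $\Lambda$ at most in $z$.
\end{definition}

Call a sheaf $\cF$ on $E\times(0,1)$ a \emph{noncharacteristic family} if every nonzero covector in its microsupport has nonzero $T^*E$-component. Let $\Lambda_s\subset S^*E$ be the set of these components over $s$, and let $\Lambda_0$ be the set of limit points of $\Lambda_s$ as $s\to0$. Write $\cF_s$ for the restriction to $E\times\{s\}$. Put $\psi\cF=(j_*\cF)|_{s=0}$, where $j$ is the inclusion into $E\times\RR$. Then $\cF_s$ is microsupported in $\Lambda_s$. By \cite[6.3.1, 6.4.4]{KS}, the sheaf $\psi\cF$ is microsupported in $\Lambda_0$, and the nonzero $T^*E$-components of $SS(j_*\cF)$ over $s=0$ also lie in $\Lambda_0$.

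\begin{lemma}\label{lem:test}
Let $K$ be a test for $\Lambda_0$ at $z$. After shrinking $K$, there is an $\epsilon>0$ such that the following holds for all small $s$ and all Legendrian disks $K'$ sufficiently $C^\infty$-close to $K$. If $\Lambda_s\cap\bigcup_{|a|\le\epsilon}K'^a$ is finite, then $m_K(\psi\cF)$ has a finite filtration whose subquotients are the Morse groups $m_{K'^a}(\cF_s)$ at the points of this set.
\end{lemma}

\begin{proof}
The equivalences of \cite{GKS} commute with restriction in the parameter $s$. Hence they commute with $j_*$ and with $\psi$. We may therefore assume that $E=\RR^m_y\times\RR_u$, that $z$ is the covector $du$ at the origin, and that $K^a$ is the conormal to $\{u=a\}$.

Let $\chi(y)\in[0,1]$ be a bump function with small support, equal to $1$ near $y=0$. Put
\[
U_a=\{u<a\chi(y)\},\qquad Z=U_\epsilon\setminus U_{-\epsilon},\qquad W(F)=\Hom(R_Z,F).
\]
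So $W(F)$ is the fiber of $\Gamma(U_\epsilon,F)\to\Gamma(U_{-\epsilon},F)$. If $\epsilon$ is small and $|a|\le\epsilon$, the outward conormals to $U_a$ over $\operatorname{supp}\chi$ meet $\Lambda_0$ at most in $z$. Over the interior of $\{\chi=1\}$ this is the hypothesis. Over the remaining compact set it follows by continuity from the case $a=0$. The microlocal Morse lemma \cite[2.7.2, 5.4.17]{KS} now gives $W(\psi\cF)\simeq m_K(\psi\cF)$.

Next, $K'$ is the conormal to $\{u=\varphi(y)\}$ for a small function $\varphi$. Replacing $u$ by $u-\varphi$ moves $Z$ noncharacteristically, so it does not change $W(\cF_s)$ when $s$ is small. After this replacement, the conormals to the $U_a$ meet $\Lambda_s$ only over the interior of $\{\chi=1\}$. The Morse lemma gives the asserted filtration on $W(\cF_s)$.

It remains to compare $W(\psi\cF)$ with $W(\cF_s)$. For small $s\ge0$, the microsupports of $R_{Z\times\RR}$ and $j_*\cF$ meet only in the zero section. By \cite[5.4.14]{KS},
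\begin{equation}\label{eq:tensor}
\sHom(R_{Z\times\RR},j_*\cF)\simeq\sHom(R_{Z\times\RR},R)\otimes j_*\cF,
\end{equation}
and this sheaf is a noncharacteristic family for small $s>0$. It has proper support over $\RR_s$. Its pushforward to $\RR_s$ thus has stalks $W(\cF_s)$ at $s>0$ and $W(\psi\cF)$ at $s=0$. The pushforward is locally constant for small $s>0$, and it is the $*$-extension of its restriction to $s>0$. So the stalks agree.
\end{proof}

\begin{remark}\label{rem:test}
We record three consequences.
\begin{enumerate}
\item Take $\cF$ to be a constant family. We see that $m_K(F)$ is unchanged when $K$ moves through disks containing $z$ which are tests on a fixed neighborhood of $z$.
\item When $K$ moves in a compact family of tests for $\Lambda_0$, the complexes $W(\psi\cF)$ and $W(\cF_s)$ form local systems. The isomorphism between them is natural, so it commutes with parallel transport.
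\item By \eqref{eq:tensor}, if $K$ is a test for the support of $F$ and $M\in\Mod_R$, then $m_K(F\otimes M)\simeq m_K(F)\otimes M$.
\end{enumerate}
\end{remark}

\subsection{Hyperbolic localization}
In suitable linear Darboux coordinates on $T_{p_j}X$, the quadratic part of $h$ is $\sum w_ax_ay_a$ with all $w_a>0$. So we can choose real Lagrangian disks $K_j^+$ and $K_j^-$ through $p_j$, on which $h$ has a nondegenerate minimum and maximum respectively. Their Legendrian lifts through $(p_j,0)$ are tests for the set $\{h=t=0\}$, which contains $\LL$. Let $m_j^\pm$ be the corresponding Morse groups.

\begin{proposition}\label{prop:local}
Let $F,G\in\cC$. If $m_j^-(F)=0$ or $m_j^+(G)=0$, then
\[
\Gamma_{\{\Phi\ge\Phi(p_j)\}}\bigl(\muhom(F,G)\bigr)_{p_j}=0.
\]
\end{proposition}

\begin{proof}
We drop the index $j$ and ignore shifts. Represent $F$ and $G$ near $(p,0)$ by sheaves on a manifold $E$, and let $H=\sHom(q_2^*F,q_1^!G)$ on $E\times E$. Near the relevant point, $S^*(E\times E)$ has coordinates $(x,t,x',t',\tau)$, with $\tau$ near $1$, and contact form
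\[
(dt+\lambda)-\tau(dt'+\lambda').
\]
The unprimed variables belong to $G$, and the Reeb field is $\partial_t$. There $H$ is microsupported in
\[
\Sigma=\{h(x)=h(x')=t=t'=0\}.
\]
The conormal to the diagonal is $D=\{x=x',\ t=t',\ \tau=1\}\simeq V$, and $\muhom(F,G)=\muhom(R_D,H)$.

A Lagrangian germ $K\subset X\times\overline X$ at $(p,p)$ determines a Legendrian germ
\[
\widehat K=\{(x,x')\in K,\ t-t'=-g(x,x'),\ \tau=1\},
\]
where $dg=(\lambda-\lambda')|_K$ and $g(p,p)=0$. Call $K$ \emph{positive} if $\hat h=h(x)-h(x')$ has a nondegenerate minimum on $K$ at $(p,p)$. In that case $\widehat K$ is a test for $\Sigma$.

\smallskip\noindent\emph{Step 1: the group in question is $m_{\widehat K}(H)$ for some positive $K$.}
Let $\varphi=\Phi(p)-\Phi$. Then $Y_\varphi h=v\Phi$, which is positive away from $p$ and nondegenerate at $p$. So for small $s>0$ the graph $K_s$ of the time $s$ flow of $Y_\varphi$ is positive. In fact $\hat h>0$ on $K_s\setminus\{(p,p)\}$ in a neighborhood which does not depend on $s$. The Legendrian $\widehat K_s$ is the image of $D$ under the contact flow of $\varphi$ in the unprimed variables.

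Choose a strict contact chart $J^1D$, with coordinates $(w,\eta,u)$, in which $D$ is the zero section. Then $H$ becomes a sheaf $H'$ on $D\times\RR_u$, and
\[
\cH:=\muhom(F,G)=\Gamma_{\{u\ge0\}}(H')|_{u=0}.
\]
Also $\widehat K_s=j^1\varphi_s$, where $\varphi_s/s\to\varphi$ smoothly as $s\to0$. Consider the noncharacteristic family $H'(w,su)$. Its nearby cycles are the specialization $\nu H'$ along $\{u=0\}$. In the region of interest, its set $\Lambda_s$ lies in the image of $\Sigma$ under $(w,\eta,u)\mapsto(w,\eta/s,u/s)$.

We claim that $j^1\varphi$ is a test for $\Lambda_0$. Suppose that $j^1(\varphi+a)(w)\in\Lambda_0$, where $w=(x,t)$. Then $t=0$. The functions $\hat h$ and $t-t'$ vanish on both $D$ and $\Sigma$, so their differentials annihilate the normal vector $j^1(\varphi+a)(w)$ to $D$. This normal vector is represented by the contact vector field of $\varphi+a$. The two conditions therefore read
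\[
(v\Phi)(x)=0,\qquad \varphi(x)+a-\lambda(Y_\varphi)(x)=0.
\]
They force $x=p$ and $a=0$, proving the claim. Lemma \ref{lem:test}, applied with $K'=j^1(\varphi_s/s)$, now gives
\[
m_{j^1\varphi}(\nu H')\simeq m_{\widehat K_s}(H).
\]

Finally, $\nu H'$ is conic in $u$, and $\Gamma_{\{u\ge0\}}(\nu H')|_{u=0}=\cH$ by \cite[4.2.3]{KS}. Consider the maps
\[
\nu H'\leftarrow\Gamma_{\{u\ge0\}}(\nu H')\to\cH\boxtimes R_{\{0\}}.
\]
Their cones are external products with $R_{(-\infty,0]}$ and $R_{(0,\infty)}$, so they have no microsupport with positive $du$-component. Hence
\[
m_{j^1\varphi}(\nu H')\simeq m_{j^1\varphi}(\cH\boxtimes R_{\{0\}})=\Gamma_{\{\varphi\le0\}}(\cH)_p,
\]
which is the group in the statement.

\smallskip\noindent\emph{Step 2: all positive $K$ give the same group.}
The tangent space at $(p,p)$ is the sum $U^+\oplus U^-$ of the unstable and stable spaces of the flow of $\hat h$. Both are Lagrangian, and the quadratic part of $\hat h$ vanishes on both. A Lagrangian plane on which this form is positive definite is transverse to $U^-$, so it is the graph of a symmetric map $U^+\to U^-$. The restriction of the form to the graph depends linearly on that map. So these planes form a convex set, and any two positive germs are joined by a path of positive germs. By Remark \ref{rem:test}(1), we may take $K=K^+\times K^-$.

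\smallskip\noindent\emph{Step 3: the product test.}
Choose strict contact charts $J^1\RR^{2n}$ for $G$ and for $F$, with base coordinates $(y,u)$ and $(y',u')$, in which the lifts of $K^+$ and $K^-$ are the fibers over the origins. Each fiber meets the relevant support only in one point. So by the refined microlocal cutoff lemma \cite[5.2.3]{KS}, we may choose the sheaves $G$ and $F$ so that their microsupports over the origin lie in the rays of $du$ and $du'$. Shrink the bases. The Reeb translates of $K^\pm$ are the fibers over the lines $\{y=0\}$ and $\{y'=0\}$. Thus over these lines, the only nonzero covectors in the microsupports are those two rays.

In particular, the restrictions $G_0$ and $F_0$ to the lines are noncharacteristic. By \cite[6.7.1]{KS}, the groups $m^+(G)$ and $m^-(F)$ are the microstalks of $G_0$ and $F_0$ at the origin. The hypothesis therefore says that $G_0$ or $F_0$ is locally constant.

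Now $\widehat K$ is the conormal to $Z=\{y=y'=0,\ u=u'\}$, near the covector $du-du'$ at the origin. This ray is the only part of $SS(H)\cap T_Z^*$ with positive $du$-component. The inclusion $\iota$ of the plane $\{y=y'=0\}$ is noncharacteristic for $H$. So \cite[6.7.1]{KS} identifies $m_{\widehat K}(H)$ with the stalk of $\mu_Z(\iota^!H)$ at $du-du'$. But $\iota^!H=\sHom(q_2^*F_0,q_1^!G_0)$ is locally constant in one of its two variables. Hence $du-du'$ is not in its microsupport, and the stalk vanishes.
\end{proof}

\begin{corollary}\label{cor:hom}
Let $F,G\in\cC_i$. Suppose that $m_j^-(F)=0$ for all $j<i$, or that $m_j^+(G)=0$ for all $j<i$. Then $\mu_i$ induces an isomorphism
\[
\Hom(F,G)\simeq\Hom_R(\mu_iF,\mu_iG).
\]
\end{corollary}

\begin{proof}
We have $\Hom(F,G)=\Gamma(\LL_{\le i},\cH)$, where $\cH=\muhom(F,G)$. Both supports lie in $\{h=0\}$. By \cite[6.4.3]{KS}, every covector in $SS(\cH)$ therefore annihilates the Hamiltonian field $v$. So $d\Phi$ lies in $SS(\cH)$ only at fixed points.

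The function $\Phi$ is proper on $\LL_{\le i}$, and its minimum value there is $\Phi(p_i)$. By the Morse lemma, $\Gamma(\LL_{\le i},\cH)$ is filtered with subquotients $\Gamma_{\{\Phi\ge\Phi(p_j)\}}(\cH)_{p_j}$ for $j\le i$. Those with $j<i$ vanish by Proposition \ref{prop:local}. So restriction to the stalk $\cH_{p_i}=\Hom_R(\mu_iF,\mu_iG)$ is an isomorphism.
\end{proof}

\section{The standard objects}\label{sec:standard}

\subsection{Passing to a cosphere bundle}\label{ssec:embedding}
To take nearby cycles we need actual sheaves. We remove the obstructions to this, including the $B$-field, by passing to a principal bundle.

Let $\pi:\wt X\to X$ be the fiber product of two bundles: the $Sp(n)$-frame bundle of the complex symplectic bundle $TX$, and a torus bundle whose Chern classes form a basis of $H^2(X;\ZZ)$. Its structure group $Q$ is compact and connected. The space $\wt X$ is $2$-connected, and $\pi^*TX$ is trivial. So the contact manifold $\wt V$ of (M3) has trivial contact distribution, and its Maslov datum is unique up to homotopy.

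As in \cite{Sh}, Gromov's $h$-principle embeds $\wt V$ in a cosphere bundle $S^*E$ with trivial symplectic normal bundle. We may take the rank of this bundle to be $4m$, with $m\ge2$. A neighborhood of $\wt V\times\{0\}$ in $\wt V\times T^*\CC^m$ is then an open subset of $S^*E$.

Now replace $X$ by $X\times T^*\CC^m$, and pull back $\wt X$. On the new factor, $\TT$ acts with weights $(1,-1)$ and $\bS$ acts by scalars, after passing to a double cover of $\bS$ if necessary. This is again a conical symplectic resolution, with skeleton $\LL\times\CC^m$. By (M3), the replacement does not affect Theorem \ref{thm:main}. From now on, the constructions of \S\S\ref{sec:geometry}--\ref{sec:microlocal} refer to the new $X$; in particular $n\geq2$.

The backward Liouville flow lifts to a contact flow of $V$. It preserves the cells, and it carries any compact set into an arbitrarily small neighborhood of the old $V$. After transporting our choices by this flow, we may assume the following. \emph{A neighborhood of $\pi^{-1}(\overline{X'})\times[-1,1]$ in $\wt V$ is an open subset of $S^*E$.} By uniqueness of the Maslov datum and (M3), a sheaf on $E$ whose microsupport lies in $\{\xi=0\}$ over some open part of this set defines a section of $\pi^*\mush_V$ there.

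\subsection{Gradings}\label{ssec:gradings}
The complex Lagrangian Grassmannian is simply connected. Hence the canonical gradings of complex Lagrangian planes in $TX$ \cite[\S3]{CKNS1} extend continuously to the $I_s$-complex Lagrangian planes. We use them to fix the shifts of rank one objects on $I_s$-holomorphic Lagrangians.

Suppose that two such Lagrangians $K$ and $T$ meet transversally at a point. Lift them to Legendrians through a common point. Then $m_K(R_T)$ is free of rank one, and its degree is a Maslov index of the graded tangent planes \cite[\S7.5]{KS}. This index is locally constant on the space of transverse pairs of $I_s$-complex Lagrangian planes, with $s$ and the base point allowed to vary. That space is connected. So the degree is always the same, and we normalize it to be zero. With this convention $\mu_j=m_K$, for any holomorphic Lagrangian disk $K$ transverse to $\LL$ at $x_j$.

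\subsection{Specialization of thimbles}

\begin{proposition}\label{prop:standard}
For each $i$ there are objects $\Delta_i,\nabla_i\in\cC_i$ such that:
\begin{enumerate}
\item $\mu_i\Delta_i\simeq R\simeq\mu_i\nabla_i$;
\item $m_j^-(\Delta_i)=0$ and $m_j^+(\nabla_i)=0$ for all $j<i$;
\item for all $j$, the microstalks $\mu_j\Delta_i$ and $\mu_j\nabla_i$ are finitely generated projective $R$-modules in degree zero.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct $\Delta_i$ from the thimbles with $s>0$. The construction of $\nabla_i$ is identical, using $s<0$ and exchanging $K_j^-$ with $K_j^+$.

\smallskip\noindent\emph{Step 1: nearby cycles.}
The sphere $S_s$ of Lemma \ref{lem:sphere} has dimension $2n\ge4$. By (M2) it carries a rank one object, which we normalize along $T_s^\uparrow$ as in \S\ref{ssec:gradings}. Pull it back to the closed Legendrian $\wt S_s=\pi^{-1}(S_s)\subset S^*E$. For one small value $s=s_1$, double it by (M5).

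The links $\wt S_s\sqcup(\wt S_s+u)$ are embedded for $0<u\le b_0$ and $0<s\le s_1$, because all Reeb chords of $S_s$ have length $2b_0$. Isotopies of closed Legendrians extend to ambient contact isotopies. So by (M1) we may first increase $u$ to $b_0$, and then let $s$ decrease. We obtain a noncharacteristic family $\cF$ over $(0,s_1)$ with
\[
\Lambda_s\subset\wt S_s\sqcup(\wt S_s+b_0).
\]
The microlocalization of $\cF_s$ along $\wt S_s$ is the pullback of the rank one object on $S_s$.

Over the region $\{\Phi<c,\ |t|<b_0/2\}$, and for small $s$, the link consists only of $\pi^{-1}(T_s^\uparrow)$. By Lemma \ref{lem:thimble}(2) and (3), the limit set $\Lambda_0$ over this region lies in $\pi^{-1}(\LL_{\le i})$. So $\psi\cF$ defines a section $\wt\Delta$ of $\pi^*\mush_{\LL_{\le i}}$ over $\{\Phi<c\}$.

\smallskip\noindent\emph{Step 2: Morse groups.}
Let $K$ be a test for $\LL_{\le i}$ at a point of this region. Then $m_K(\wt\Delta)$ is a local system on the fiber $Q$ of $\pi$. In a product chart, its stalk at $g\in Q$ is the Morse group of $\psi\cF$ for the test $K\times T_g^*Q$. Lemma \ref{lem:test} computes this group from the intersections of $T_s$ with a Lagrangian disk close to $K$. We apply this three times.

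(a) Let $K=K_j^-$ with $j<i$. If $\Phi(p_j)=\Phi(p_i)$, then $T_s$ stays away from $p_j$ by Lemma \ref{lem:thimble}(2). Otherwise $\Phi(p_j)>\Phi(p_i)$. For small $s$, the function $h_s$ still has its maximum at $p_j$ on a fixed small disk in $K$. On that disk, Lemma \ref{lem:twistor}(2) gives
\[
h_s\le h_s(p_j)<h_s(p_i).
\]
In both cases the disk misses $T_s$. Hence $m_j^-(\wt\Delta)=0$.

(b) Let $K$ be a holomorphic Lagrangian disk transverse to $\LL$ at $x_j$. By the holomorphic Darboux theorem with parameters, $K$ is a smooth limit of $I_s$-holomorphic Lagrangian disks. For fixed small $s$, Sard's theorem lets us translate such a disk slightly in its Darboux chart to make it transverse to $T_s$. By \S\ref{ssec:gradings}, each of the finitely many intersection points contributes $R$ in degree zero. So $\mu_j\wt\Delta$ is a local system of free modules of finite rank, in degree zero.

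(c) Let $K$ be a holomorphic Lagrangian disk transverse to $\LL_i$ at $p_i$. By Lemma \ref{lem:thimble}(1), there is exactly one intersection point. So $\mu_i\wt\Delta$ has rank one. By Remark \ref{rem:test}(2), its monodromy along loops in $Q$ is that of $\cF_s$, which is trivial. Hence $\mu_i\wt\Delta$ is the constant local system $R$.

\smallskip\noindent\emph{Step 3: descent.}
Over a small open set $U\subset\LL_{\le i}$, a section of $\pi^*\mush_{\LL_{\le i}}$ is a local system on $Q$ with values in $\mush_{\LL_{\le i}}(U)$. Taking the colimit over $Q$ is left adjoint to pullback. It is a finite colimit, so it commutes with restriction and with Morse groups. These local left adjoints therefore glue. Applied to $\wt\Delta$, they give an object over $\{\Phi<c\}$, and hence by \S\ref{ssec:facts} an object $\Delta'\in\cC_i$. It satisfies
\[
m_K(\Delta')=C_*\bigl(Q;m_K(\wt\Delta)\bigr).
\]
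Let $d=\dim Q$. By Step 2, we have $m_j^-(\Delta')=0$ for $j<i$, and $\mu_i\Delta'=C_*(Q;R)$. Moreover, every $\mu_j\Delta'$ is a perfect complex with Tor-amplitude in $[-d,0]$.

Consider the subcategory of $\cC_i$ on which $m_j^-$ vanishes for all $j<i$. It is closed under shifts and retracts, and $\mu_i$ is fully faithful on it by Corollary \ref{cor:hom}. Since $Q$ is a closed oriented manifold, both $R$ and $R[d]$ are retracts of $C_*(Q;R)$. So $\Delta'$ has a retract $\Delta_i$ with $\mu_i\Delta_i=R$, and $\Delta_i[d]$ is also a retract of $\Delta'$. This gives (1) and (2). Finally, $\mu_j\Delta_i$ is perfect with Tor-amplitude in $[-d,0]\cap[0,d]=\{0\}$, which gives (3).
\end{proof}

\section{Betti category $\cO$}\label{sec:betti}

\subsection{The exceptional collection}

\begin{proposition}\label{prop:exceptional}
\begin{enumerate}
\item For $F\in\cC_i$ we have $\Hom(\Delta_i,F)\simeq\mu_iF$.
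\item For $M\in\Mod_R$, the complex $\Hom(\Delta_k,\nabla_i\otimes M)$ is $M$ if $k=i$, and zero otherwise.
\item Every $F\in\cC$ has a finite filtration whose subquotients, from subobject to quotient, are $\Delta_N\otimes M_N,\dots,\Delta_1\otimes M_1$ for some $M_i\in\Mod_R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) follows from Corollary \ref{cor:hom} and Proposition \ref{prop:standard}. It gives (2) when $k\ge i$. When $k<i$, both objects lie in $\cC_i$, and $m_j^+(\nabla_i\otimes M)=0$ for $j<i$ by Remark \ref{rem:test}(3). Corollary \ref{cor:hom} identifies the complex with $\Hom_R(\mu_i\Delta_k,M)=0$.

For (3), let $F\in\cC_i$. By (1), the evaluation map $\Delta_i\otimes\mu_iF\to F$ becomes an isomorphism after applying $\mu_i$. So its cone lies in $\cC_{i-1}$, and we conclude by induction.
\end{proof}

\subsection{The Betti algebra}\label{ssec:proof}
Following \cite[\S4.1]{Ro}, we call a finitely generated projective $R$-algebra $A$ \emph{split quasi-hereditary} if it has modules $\Delta_1,\dots,\Delta_N$, finitely generated and projective over $R$, with the following properties:
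\begin{itemize}
\item $\End_A(\Delta_i)=R$, and $\Hom_A(\Delta_i,\Delta_j)=0$ for $i>j$.
\item There are surjections $P_j\to\Delta_j$ such that $\bigoplus P_j$ is a projective generator. The kernel of each is filtered by modules $\Delta_i\otimes M$, with $i>j$ and $M$ finitely generated projective over $R$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (M4), the functor $\mu_j$ is corepresented by a compact object $P_j$. The $\mu_j$ are jointly conservative, because the kernel of $\mu_i$ on $\cC_i$ is $\cC_{i-1}$. So $P=\bigoplus P_j$ is a compact generator, and
\[
\Hom(P,-)=\textstyle\bigoplus_j\mu_j:\ \cC\xrightarrow{\ \sim\ }\Mod_A,\qquad A:=\End(P).
\]

Filter $P_j$ as in Proposition \ref{prop:exceptional}(3), with subquotients $\Delta_i\otimes M_{ji}$. By Proposition \ref{prop:exceptional}(2), there are isomorphisms, natural in $M\in\Mod_R$,
\[
\Hom_R(M_{ji},M)\simeq\Hom(P_j,\nabla_i\otimes M)\simeq\mu_j(\nabla_i)\otimes M.
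\]
So $M_{ji}$ is the dual of $\mu_j\nabla_i$. It is a finitely generated projective module in degree zero, it vanishes for $i<j$, and it is $R$ for $i=j$. Consequently $\Hom(P_k,P_j)=\mu_kP_j$ is filtered by the modules
\[
\mu_k(\Delta_i)\otimes\mu_j(\nabla_i)^\vee.
\]
These are finitely generated, projective and in degree zero by Proposition \ref{prop:standard}(3). Hence so is $A$.

The complex underlying the module attached to $F$ is $\bigoplus_j\mu_jF$, which proves (1). The objects $\Delta_i\otimes M_{ji}$ lie in the heart, so the filtration of $P_j$ is a filtration by submodules, with top quotient $\Delta_j$. Together with Proposition \ref{prop:exceptional}(1), this proves (2).

For (3), let $R\to R'$ be a ring homomorphism. Extension of scalars on microsheaves is left adjoint to restriction of scalars, and both commute with microstalks. So $P_j\otimes R'$ corepresents $\mu_j$ over $R'$, and
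\[
\Hom(P_k\otimes R',P_j\otimes R')=\mu_k(P_j)\otimes R'.
\]
Finally $H^2(X;R^\times)=\operatorname{Hom}(H_2(X;\ZZ),R^\times)$, so every $B$-field is a specialization of the tautological one over $\ZZ[H_2(X;\ZZ)]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:field}]
The theorem identifies $\cO^{\Bet}_{R,\beta}$ with the finite-dimensional modules over the quasi-hereditary algebra $A$. Such an algebra has finite global dimension, so $\Perf_A$ is their bounded derived category. The last statement follows from the microlocal Riemann--Hilbert correspondence \cite[Theorem 1.2 and the remark following it]{CKNS2}. It identifies regular holonomic $(\cW_X,F_X)$-modules supported on $\LL$ with perverse microsheaves of finite rank on $\LL$, for the canonical Maslov datum.
\end{proof}

\section{Fukaya categories}

\subsection{The partially wrapped category}
We use \cite[Theorem 1.4]{GPS}. It applies to a stably polarized real analytic Liouville manifold which is Weinstein up to deformation, with a stop whose relative core $\mathfrak c$ is subanalytic and isotropic. It identifies the opposite of the partially wrapped Fukaya category with $\mush_{\mathfrak c}(\mathfrak c)^c$, and sends cocores to corepresentatives of microstalks.

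\begin{proof}[Proof of Corollary \ref{cor:fuk}]
The core of $X$ is the compact fiber over the cone point. It is $\TT$-invariant, so it lies in $\LL$. Since $\LL$ is closed and $\bS$-invariant, it is the relative core of $(X,\partial_\infty\LL)$. It is an algebraic Lagrangian, and the Weinstein hypothesis was checked in \S\ref{ssec:lagrangians}. So $\cW(X,\partial_\infty\LL)^{op}\simeq\cC^c\simeq\Perf_A$, and the cocores, suitably graded, correspond to the projective modules $P_j$.

The filtrations of the $P_j$ show, by descending induction on $j$, that the $\Delta_j$ are perfect. They also show that the $\Delta_j$ generate $\Perf_A$. They form an exceptional collection by Proposition \ref{prop:exceptional}(1).
\end{proof}

\subsection{Examples}

\begin{example}
Let $X=T^*\mathbb P^1$, so that $\LL$ is the union of the zero section and a cotangent fiber, and $\beta\in R^\times$. With the appropriate orientation of $\mathbb P^1$, perverse microsheaves are diagrams $x:M_1\to M_2$, $y:M_2\to M_1$ with $1-xy=\beta$ on $M_2$. The algebra $A_{R,\beta}$ is free of rank $5$. Over a field it is semisimple for $\beta\ne1$, and for $\beta=1$ it is the algebra of the principal block for $\mathfrak{sl}_2$.
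\end{example}

\begin{example}
The Hilbert scheme of $k$ points in $\CC^2$ is a quiver variety, and the action induced by $z\cdot(a,b)=(za,z^{-1}b)$ has isolated fixed points, indexed by the partitions of $k$. Its Fukaya category stopped at $\partial_\infty\LL$, with integer coefficients, is therefore the perfect derived category of a split quasi-hereditary $\ZZ$-algebra with weights indexed by these partitions.
\end{example}

\end{document}
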